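\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A $p$-adic Weyl law]{A $p$-adic Weyl law for overconvergent Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the slopes of $U_p$ on overconvergent forms for a totally definite quaternion algebra, where $p\geq 5$ is totally split and the weight is a fixed limit of integer weights. We show that the slopes obey a Weyl law if and only if no component of the weight is $p$-adically Liouville.\\
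In particular the law holds in every integer weight. There we locate each vector of partial slopes up to a logarithmic error.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a totally real field of degree $d$ in which $p$ splits completely, and let $D$ be a totally definite quaternion algebra over $F$, split above $p$. Overconvergent automorphic forms for $D$ were defined by Buzzard in \cite{Bu}. If $D$ is split at all finite places, their eigenvariety is the cuspidal Hilbert eigenvariety, see \cite{Bi1}. For a fixed weight $\kappa$, a fixed central character and a sufficiently small tame level, such a form is an $h$-tuple of power series in $d$ variables, where $h$ is a class number. The valuations of the non-zero eigenvalues of the compact operator $U_p=U_1\cdots U_d$ are its \emph{slopes}. We write $N_\kappa(t)$ for the number of slopes $\leq t$.

The Newton polygon of $U_p$ lies above the polygon with slopes $|\mathbf i|=i_1+\dots+i_d$, where each $\mathbf i\in\N^d$ is counted $h$ times (see \cite{WXZ}, \cite{Bi2}, and the earlier bound of \cite{Wan} for modular curves). It is a basic problem to decide whether this bound is asymptotically attained, that is, whether
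\begin{equation}\label{weyl}
N_\kappa(t)\sim \frac{h}{d!}\,t^d\qquad\text{as }t\to\infty.
\end{equation}
For modular curves, such an analogue of Weyl's law is proposed in Calegari's notes \cite{Ca}; see also \cite{Vo}.

Some cases with $F=\Q$ and $p\leq 3$ were computed explicitly in \cite{Sm} and \cite{BC}. The ghost conjecture of Bergdall--Pollack \cite{BP} was proved by Liu--Truong--Xiao--Zhao \cite{LTXZ} for $p\geq 11$ and residual representations which are reducible and very generic at $p$, and non-generic cases are treated by Wang \cite{Wang}. These theorems give the slopes exactly, but they impose conditions on the residual representation and concern forms which are overconvergent at a single prime. For $d>1$, Ren--Zhao \cite{RZ} control the slopes near the boundary of weight space, extending \cite{LWX}. In an integer weight with $d>1$, we know of no previous result giving the order of growth of $N_\kappa(t)$.

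In this paper we settle the problem for $p\geq5$ and all $\kappa=(\kappa_1,\dots,\kappa_d)\in\W^d$, where $\W=\Z/(p-1)\times\Z_p$ is the closure of $\Z$ in weight space. No assumption is made on residual representations. The answer depends on the Diophantine properties of the weight.
\begin{theorem}\label{introiff}
Let $p\geq 5$ and $\kappa\in\W^d$. Then \eqref{weyl} holds if and only if none of $\kappa_1,\dots,\kappa_d$ is Liouville.
\end{theorem}
Liouville weights are discussed in section 3. Roughly, $M_{\kappa_w}(T)$ denotes the best $p$-adic precision with which $\kappa_w$ is approximated by another integer in $[0,T]$, and $\kappa_w$ is Liouville unless $M_{\kappa_w}(T)=o(T)$.

The positive half of the theorem follows from a more precise statement. A \emph{slope vector} is the tuple of valuations of a system of non-zero eigenvalues of $U_1,\dots,U_d$. It is counted with algebraic multiplicity.
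\begin{theorem}\label{introlabel}
Let $p\geq5$ and suppose that no $\kappa_w$ is Liouville. Then there is a constant $c$ such that the slope vectors can be listed as $\lambda(a,\mathbf i)$, with $1\leq a\leq h$ and $\mathbf i\in\N^d$, in such a way that
\begin{equation*}
|\lambda_w(a,\mathbf i)-i_w|\leq c\,M_{\kappa_w}(c\,i_w)\qquad(1\leq w\leq d).
\end{equation*}
If $\kappa$ is an integer weight, possibly twisted by a character of conductor dividing $p$, the right hand side is $O(\log(i_w+2))$, and
\begin{equation*}
N_\kappa(t)=\frac{h}{d!}\,t^d+O(t^{d-1}\log t).
\end{equation*}
\end{theorem}
The proof decomposes the Banach space of overconvergent forms into finite-dimensional blocks, on each of which the partial slopes lie in short intervals (Theorem \ref{blocks}). This gives convergent spectral expansions of the kind studied for modular curves in \cite{GM} and \cite{Lo}.

We remark that $p\geq5$ is used only at the start of subsection 3.2. Both theorems hold for $p=2,3$ if no $\kappa_w$ lies in $\Z$. We do not treat primes which are not totally split.

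The main estimate, in section 4, concerns the truncation in degree $n$ of a matrix attached to one vertex of the Bruhat--Tits tree. Its determinant vanishes at certain integer weights. These are the ghost zeros of \cite{BP}. The rank argument which produces them, and the idea of combining them with an integrality estimate on a disk of weights, come from \cite{LTXZ}. As in \cite{LWX}, we use a classical weight to see that such an estimate is attained. The new point is that, after removing one scalar factor, the entries of the inverse and of the Schur complement at distance $\ell$ from the truncation have only $O(\ell)$ poles. They therefore vary continuously with the weight, uniformly in $n$, up to small divisors. In section 5 this yields gaps in the spectrum of each of the operators $U_w$, which are not compact when $d>1$. Section 6 deals with Liouville weights.

Appendix A contains two elementary estimates for valuations, and Appendix B recalls how to obtain a projector from a resolvent.

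\section{General setup}
We write $v$ for the valuation with $v(p)=1$, and $t_+=\max(t,0)$ for real $t$. Matrices act on row vectors, and operators are written on the right.

\subsection{Weights and forms}
An element $\kappa$ of $\W=\varprojlim\Z/(p-1)p^m$ defines a character $\gamma\mapsto\gamma^\kappa$ of $\Z_p^\times$. Binomial coefficients are formed with the image of $\kappa$ in $\Z_p$. For $\gamma\in\Z_p^\times$ and $\delta\in\Z_p$ we put
\begin{equation*}
(\gamma+\delta t)^\kappa=\gamma^\kappa\sum_{u\geq0}\binom{\kappa}{u}(\delta t/\gamma)^u\in\Z_p[[t]].
\end{equation*}
Let $\Iw\subset\GL_2(\Z_p)$ consist of the matrices which are upper triangular modulo $p$. Identify $(D\otimes\Q_p)^\times$ with $\GL_2(\Q_p)^d$. Let $Z$ be the centre of the finite adelic group $D_f^\times$, fix a compact open subgroup $K^p$ away from $p$, and put $\mathcal X=D^\times\backslash D_f^\times/K^p$. We assume throughout that every compact subgroup of $\mathrm{PGL}_2(\Q_p)^d$ acts freely on $\mathcal X/Z$. This holds if $K^p$ is sufficiently small. Set
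\begin{equation*}
\mathsf E=\mathcal X/Z\,\Iw^d,\qquad h=\#\mathsf E.
\end{equation*}

Fix a finite extension $L/\Q_p$, an element $\kappa\in\W^d$, and continuous $L$-valued characters $\psi_w$ of $\Z_p^\times$ and $\omega$ of $Z/F^\times(Z\cap K^p)$. We require that $\omega(u)=u^{\kappa_w}\psi_w(u)^2$ on the units at the $w$th prime above $p$, and we put $\psi_w(p)=1$. The classical weight $(k_w)$ corresponds to $\kappa_w=k_w-2$.

For $r\in[0,1)^d$, let $\mathcal A_r$ be the completion of $L[z_1,\dots,z_d]$ for the Gauss norm with $\|z_w\|_r=p^{r_w}$. Let $g=\sm{\alpha}{\beta}{\gamma}{\delta}$ be an integral matrix in the $w$th factor $\GL_2(\Q_p)$, with $p\mid\gamma$ and $p\nmid\delta$. It acts on the variable $z=z_w$ by
\begin{equation*}
(f|g)(z)=\psi_w(\det g)(\gamma z+\delta)^{\kappa_w}f\Bigl(\frac{\alpha z+\beta}{\gamma z+\delta}\Bigr).
\end{equation*}
The group $\Iw^d$ acts by isometries, and $\|g-1\|\leq p^{-1}$ for $g$ in an open subgroup.
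\begin{definition}[{see \cite[Part III]{Bu}}]
The space $S_r$ of \textbf{overconvergent forms} consists of the functions $\phi:\mathcal X\to\mathcal A_r$ such that $\phi(x\zeta g)=\omega(\zeta)\phi(x)|g$ for $\zeta\in Z$ and $g\in\Iw^d$. It carries the supremum norm $\|\cdot\|_r$ and the commuting operators
\begin{equation*}
(\phi U_w)(x)=\sum_g\phi(xg^{-1})|g,
\end{equation*}
where $g$ runs over $\Iw\backslash\Iw\sm p001\Iw$ in the $w$th factor.
\end{definition}
A set of representatives for $\mathsf E$ identifies $S_r$ with $\mathcal A_r^h$, isometrically for all $r$. This gives an orthogonal basis of \emph{monomials}, with $h$ of them in each degree $\mathbf i\in\N^d$. The $U_w$ have norm at most $1$, and $U_p$ maps $S_r$ continuously into $S_{r'}$ for all $r,r'$. Hence $U_p$ is compact, and the slope vectors do not depend on $r$.

\subsection{A factorization of $U_w$}
Let $g_0,\dots,g_p$ represent $\GL_2(\Z_p)/\Iw$. For $a\neq b$, the matrix $g_a^{-1}g_b=\sm{\alpha}{\beta}{\gamma}{\delta}$ has $\gamma\in\Z_p^\times$. For $\kappa\in\W$, the \textbf{vertex matrix} $C=C(\kappa)$ has rows and columns indexed by $\{0,\dots,p\}\times\N$, and is given by
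\begin{equation*}
\sum_{j\geq0}C_{(a,i),(b,j)}t^j=(\alpha+\beta t)^i(\gamma+\delta t)^{\kappa-i}\quad(a\neq b),\qquad C_{(a,i),(a,j)}=0.
\end{equation*}
Its entries lie in $\Z_p$. We call $i$ the degree of the index $(a,i)$.

Fix $w$. Let $\Iw^{(w)}$ be the product of the other Iwahori groups, let $\mathcal B\subset\mathcal A_r$ consist of the series not involving $z_w$, and put $\mathcal H=\mathcal B^{\mathsf E}$. The fibres of $\mathsf E\to\mathcal X/Z\,\GL_2(\Z_p)\Iw^{(w)}$ have $p+1$ elements, and we call them \emph{vertices}.
\begin{lemma}\label{factor}
After choosing suitable representatives for $\mathsf E$ and rescaling by units, write forms as $\sum_if_iz_w^i$ with $f_i\in\mathcal H$. Then
\begin{equation*}
U_w=C\cdot\diag(p^j)\cdot\Theta.
\end{equation*}
Here $C$ is a direct sum, over the vertices, of vertex matrices of weight $\kappa_w$, and $j$ is the degree in $z_w$. The operator $\Theta$ acts in each degree by one isometric automorphism of $\mathcal H$, which is given by an $h\times h$ matrix over $\mathcal O_L[\Iw^{(w)}]$.
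\end{lemma}
\begin{proof}
The element $\varpi=\sm01p0$ of the $w$th factor normalizes $\Iw$ and has central square. By our assumption on $K^p$, it induces an involution $b\mapsto\bar b$ of $\mathsf E$ without fixed points. Choose representatives with $x_{\bar b}\in x_b\varpi Z$. Multiplying them by elements of $Z\,\Iw^{(w)}$, we can arrange that those in any one vertex have the form $x_a=xg_a$, with $g_a$ as above. Then $x_{\bar b}=x_b\varpi u_b$ with $u_b\in Z\,\Iw^{(w)}$.

As $\Iw\sm p001\Iw=(\GL_2(\Z_p)\smallsetminus\Iw)\varpi$, we have
\begin{equation*}
(\phi U_w)(x_{\bar b})=\sum_{a\neq b}\phi(x_a)|g_a^{-1}g_b\varpi u_b,
\end{equation*}
where $a$ runs over the vertex of $b$ and $Z$ acts by $\omega$. Apart from the factor $\psi_w$, the matrix $g_a^{-1}g_b\varpi$ sends $z^i$ to $(\alpha+\beta pz)^i(\gamma+\delta pz)^{\kappa_w-i}$. The lemma follows on taking the $\psi_w(\det g_a)^{-1}\phi(x_a)$ as coordinates.
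\end{proof}

\section{Liouville weights}
In this section and the next, $\kappa$ is a single element of $\W$.

\subsection{Approximation by integers}
For $\theta\in\W$, let $\nu(\theta)$ be the valuation of its image in $\Z_p$ if $\theta\in(p-1)\W$, and let $\nu(\theta)=0$ otherwise.
\begin{definition}
Let $M_\kappa(T)$ be the maximum of $1$ and the numbers $\nu(\kappa-k)$, for integers $k\neq\kappa$ with $0\leq k\leq T$. We call $\kappa$ \textbf{Liouville} if $M_\kappa(T)/T$ does not tend to $0$ as $T\to\infty$.
\end{definition}
We note the following.
\begin{enumerate}[(i)]
\item If $k_0$ is an integer with $\kappa\equiv k_0\bmod p-1$, then $\kappa$ is Liouville exactly when $(\kappa-k_0)/(p-1)\in\Z_p$ has type less than $1$ in the sense of \cite[Definition 13.1.1]{Ke}.
\item We always have $M_\kappa(T)\geq\log_pT-3$.
\item If the image of $\kappa$ in $\Z_p$ is an integer, or more generally an algebraic number, then $M_\kappa(T)=O(\log T)$ by the product formula.
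\end{enumerate}
\begin{example}
Let $k_1=0$ and $k_{j+1}=k_j+(p-1)p^{k_j}$. The limit $\kappa$ of this sequence satisfies $\nu(\kappa-k_j)=k_j$, so it is Liouville.
\end{example}

\subsection{Cuts}
Fix an element $\chi$ of the subgroup $\Z/(p-1)$ of $\W$ such that
\begin{equation}\label{chi}
2\chi-\kappa\notin\Z.
\end{equation}
If $\kappa\notin\Z$ we can take $\chi=0$. If $\kappa\in\Z$ we take any $\chi$ with $2\chi\neq0$, which exists as $p\geq5$.
\begin{definition}\label{cut}
Let $0<\epsilon\leq1$ and let $s\geq1$ be an integer. An integer $n\geq1$ is an $(\epsilon,s)$\textbf{-cut} for $\kappa$ if
\begin{enumerate}[(i)]
\item $\kappa\equiv n-1+\chi \bmod (p-1)p^{3s}$;
\item $\nu(\kappa-k)\leq s+\epsilon|k+1-2n|$ for all integers $k$ with $n\leq k<(p+1)n$.
\end{enumerate}
\end{definition}
\begin{lemma}\label{cutsexist}
Suppose that $\kappa$ is not Liouville, and fix $\epsilon$. There are arbitrarily large $s$ with the following property: for some $c$ and all large $T$, the interval $[T,T+cM_\kappa(3pT)]$ contains an $(\epsilon,s)$-cut.
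\end{lemma}
\begin{proof}
Put $\theta=2\chi-\kappa-1$. For infinitely many $s$, every integer $y\equiv\theta\bmod(p-1)p^s$ has $|y|\geq p^{s-1}/2$. Otherwise the smaller representatives for $s$ and $s+1$ would agree for all large $s$, contradicting \eqref{chi}. Take such an $s$, so large that
\begin{equation*}
\frac{16}{\epsilon}\,\Sigma\leq\frac12p^{-3s-1},\qquad\text{where }\Sigma=\sum_{m>m_0}mp^{-m},\quad m_0=\frac{\epsilon p^{s-1}}2.
\end{equation*}
Write $M=M_\kappa(3pT)$ and $H=cM$, with $c\geq1/\epsilon$. For large $T$ we have $H\leq T$, and $\kappa$ is not an integer $\geq T$. At least $Hp^{-3s-1}-1$ integers $n\in[T,T+H]$ satisfy (i).

Suppose that (ii) fails for such an $n$ and some $k$. Then $\nu(\kappa-k)>s$, so $k+1-2n\equiv\theta\bmod(p-1)p^s$. It follows that $\nu(\kappa-k)>m_0$. Moreover $|k+1-2n|<\nu(\kappa-k)/\epsilon\leq H$. Thus each $k$ excludes at most $2\nu(\kappa-k)/\epsilon$ values of $n$, and all relevant $k$ lie in an interval of length $4H$.

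Let $k^*$ maximize $\nu(\kappa-k)$ among them. For the others, $v(k-k^*)\geq\nu(\kappa-k)>m_0$. So the sum of $\nu(\kappa-k)$ over the relevant $k$ is at most $M+8H\Sigma$. At most $2M/\epsilon+Hp^{-3s-1}/2$ values of $n$ are therefore excluded, and one remains if $c$ is large.
\end{proof}

\section{Truncations of the vertex matrix}
Fix a vertex matrix $C$ and an integer $n\geq1$. Let $\mathsf N$ be the set of indices of degree less than $n$. Subscripts $-$ and $+$ refer to $\mathsf N$ and its complement. Writing $C$ in blocks accordingly, we put, when $A$ is invertible,
\begin{equation*}
C=\begin{pmatrix}A&B\\B'&A'\end{pmatrix},\qquad
C^\sharp=\begin{pmatrix}A^{-1}&A^{-1}B\\-B'A^{-1}&A'-B'A^{-1}B\end{pmatrix}.
\end{equation*}
Then $f'=fC$ is equivalent to $(f'_-,f_+)C^\sharp=(f_-,f'_+)$.

Let $x=(a,i)$ and $y=(b,j)$ be indices. By Cramer's rule,
\begin{equation}\label{cramer}
C^\sharp_{xy}=\pm\det C_{I,J}/\det A.
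\end{equation}
The row set $I$ and the column set $J$ are obtained from $\mathsf N$ as follows. We add the row $x$ if $i\geq n$, and remove the column $x$ if $i<n$. We add the column $y$ if $j\geq n$, and remove the row $y$ if $j<n$. Put
\begin{equation*}
q=q(x,y)=\#J-\#\mathsf N\in\{-1,0,1\},\qquad \ell=\ell(x,y)=|i-n|+|j-n|+1.
\end{equation*}
Note that $(\sigma^{-1}C)^\sharp_{xy}=\sigma^{-q}C^\sharp_{xy}$ for any non-zero scalar $\sigma$.
\begin{theorem}\label{local}
Let $0<\epsilon\leq1$. There are constants $s_0$ and $c$, depending only on $p$ and $\epsilon$, with the following property. Let $n$ be an $(\epsilon,s)$-cut for $\kappa$ with $s\geq s_0$, and put $\kappa^\circ=n-1+\chi$. Then $A(\kappa)$ and $A(\kappa^\circ)$ are invertible, and there is $\sigma\in\Q_p^\times$, independent of $g_0,\dots,g_p$, such that $|v(\sigma)|\leq cM_\kappa(3pn)$ and
\begin{equation*}
\bigl|\sigma^{-q}C^\sharp_{xy}(\kappa)-C^\sharp_{xy}(\kappa^\circ)\bigr|\leq c\,p^{3\epsilon\ell-s}\qquad\text{for all }x,y.
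\end{equation*}
\end{theorem}
For the proof, let $P\geq p$ be a power of $p$, to be chosen in terms of $\epsilon$, and let $E=(p-1)P$. We consider the weights
\begin{equation*}
\kappa(\mu)=\kappa^\circ+E\mu,\qquad\mu\in\Z_p.
\end{equation*}
Since $\gamma^E\equiv1\bmod p^2$ for $\gamma\in\Z_p^\times$, the function $\gamma^{\kappa(\mu)}$ is a unit of $\Z_p\langle\mu\rangle$. So the entries of $C$ lie in the Tate algebra $\Q_p\langle\mu\rangle$. In this section $\|\cdot\|$ is the Gauss norm on its field of fractions. We write $X\lesssim X'$ if $X\leq c\,p^{c'\ell/P}X'$, where $c'$ is an absolute constant and $c$ depends only on $p$ and $P$.

Let $\bar\chi\in\{1,\dots,p-1\}$ represent $\chi$, and put $\Lambda=\bar\chi P+E\N$. For $l\in\Lambda$, the weight at the point $\mu_l=l/E$ is the integer $n-1+l$. Let $\Lambda(t)$ be the number of $l\in\Lambda$ with $l\leq t$. The $l\in\Lambda$ with $v(\mu_l)>0$ are exactly the elements of $p\Lambda$, and hence
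\begin{equation}\label{count}
\sum_{l\in\Lambda,\ t<l\leq pt}v(\mu_l)=\Lambda(t).
\end{equation}

\subsection{Classical weights}
Let $V_k$ be the module of homogeneous polynomials of degree $k$ on $\Z_p^2$. Let $X_a,Y_a$ be the linear forms given by the rows of $g_a^{-1}$. For $a\neq b$ and integers $k\geq i$, the definition of $C$ says that
\begin{equation}\label{poly}
C_{(a,i),(b,j)}(k)\text{ is the coefficient of }X_b^{k-j}Y_b^j\text{ in }X_a^iY_a^{k-i}.
\end{equation}
For $a=b$ this is still true unless $i+j=k$.
\begin{lemma}\label{anchor}
In weight $\kappa^\circ$ we have $B=0$ and $v(\det A)=(p-\bar\chi)n$, and $pA^{-1}$ is integral. In particular, $pC^\sharp(\kappa^\circ)$ is integral.
\end{lemma}
\begin{proof}
Let $\gamma_{ab}$ be the value of $Y_a$ on the first column of $g_b$. Let $\Gamma_\chi$ be the matrix with entries $\gamma_{ab}^\chi$ off the diagonal and $0$ on it. Since $(\gamma+\delta t)^\chi=\gamma^\chi$, it follows from \eqref{poly} that $B=0$, and that $A$ is the matrix of $\Gamma_\chi\otimes1$ on $V_{n-1}^{p+1}$ with respect to two $\Z_p$-bases.

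If $\chi=0$, let $\mathbf J$ be the matrix with all entries $1$. Then $\Gamma_\chi=\mathbf J-1$ has determinant $\pm p$ and inverse $\mathbf J/p-1$.

Let $\chi\neq0$. For $a\neq a'$, the ratio $\gamma_{ab}/\gamma_{a'b}$ runs once through $\mathbb F_p^\times$ as $b\neq a,a'$ varies. Hence $\Gamma_\chi\Gamma_{-\chi}^{\mathrm t}=p$. Modulo $p$, the rows of $\Gamma_\chi$ are values of the polynomials $Y_a^{\bar\chi}\in V_{\bar\chi}$, so the rank is at most $\bar\chi+1$. Thus $v(\det\Gamma_\chi)\geq p-\bar\chi$, and likewise $v(\det\Gamma_{-\chi})\geq\bar\chi+1$. The two valuations add up to $p+1$, so both inequalities are equalities.
\end{proof}
For $l\in\Lambda$ we define
\begin{equation*}
m(l)=\bigl((p+1)\min(n,l)-n-l\bigr)_+,\qquad
m'(l)=\begin{cases}1&\text{if }n<l\leq pn,\\-1&\text{if }n/p<l\leq n,\\0&\text{otherwise.}\end{cases}
\end{equation*}
The next lemma uses the rank argument of \cite{LTXZ}.
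\begin{lemma}\label{zeros}
At $\mu_l$, the function $\det A$ vanishes to order at least $m(l)$. The minor $\det C_{I,J}$ in \eqref{cramer} vanishes to order at least $m(l)-1$, and to order at least $m(l)+qm'(l)$ if $|l-n|>\ell$.
\end{lemma}
\begin{proof}
It suffices to bound the coranks in weight $k=n-1+l$. Call a row $(a',i')\in I$ \emph{plain} if $i'\leq k$ and $(a',k-i')\notin J$. By \eqref{poly}, the plain rows lie in the image of one linear map $V_k\to\Z_p^J$. So the corank is at least the number of plain rows minus $n+l$.

The matrix $A$ has $(p+1)\min(n,l)$ plain rows, which gives the first claim. To pass to $C_{I,J}$ we add $q+1$ rows and columns in total, and the size grows by $q$. So the corank drops by at most $1$.

If $l>n+\ell$, all $(p+1)n+q$ rows are plain, and the corank is at least $pn-l+q$.

Let $l<n-\ell$. The $(p+1)l$ rows of degree less than $l$ belong to $I$. They are plain, with at most one exception if a column was added. If the column $(a,i)$ was removed, consider $(a,k-i)$. Its degree lies in $[l,n)$, and it is not the row $y$, since $i+j>k$. So it is a further plain row. There are thus at least $(p+1)l-q$ plain rows, and the corank is at least $pl-n-q$.
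\end{proof}

\subsection{Gauss norms}
We put
\begin{equation*}
\rho_i=\lfloor i/pP\rfloor!,\qquad\tau_i=1/\lfloor i/P\rfloor!,\qquad\text{so that}\quad v(\rho_i\tau_i)=-\lfloor i/pP\rfloor.
\end{equation*}
\begin{lemma}\label{gauss}
\begin{enumerate}[(i)]
\item We have
\begin{equation*}
\det A=H(\mu)\prod_{i<n}(\rho_i\tau_i)^{p+1}\prod_{l\in\Lambda}(\mu-\mu_l)^{m(l)},
\end{equation*}
where $H\in\Z_p\langle\mu\rangle$ and $v(H(0))$ is bounded in terms of $p$ and $P$.
\item We have $\|C^\sharp_{xy}\|\lesssim p^{qn/pP}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $a$. For $b\neq a$, let $\xi_b=\alpha/\gamma\in\Z_p$, where $g_a^{-1}g_b=\sm\alpha\beta\gamma\delta$. Repeat the $p$ numbers $\xi_b$ periodically, and let $Q_i(z)$ be the monic polynomial whose roots are the first $i$ terms of this sequence. Let $Q$ be the block diagonal matrix whose entry at $((a,i),(a,i'))$ is the coefficient of $z^{i'}$ in $Q_i$. It is integral and unipotent lower triangular. The entry of $\widetilde C=QC$ at $((a,i),(b,j))$, for $a\neq b$, is the coefficient of $t^j$ in
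\begin{equation*}
Q_i\Bigl(\frac{\alpha+\beta t}{\gamma+\delta t}\Bigr)(\gamma+\delta t)^{\kappa^\circ}\cdot(\gamma+\delta t)^{E\mu}.
\end{equation*}
The factor before the dot lies in $t^{\lfloor i/p\rfloor}\Z_p[[t]]$. So only the $\binom{E\mu}{u}$ with $u\leq j-\lfloor i/p\rfloor$ occur. For these $u$, the product $\lfloor u/P\rfloor!\,\lfloor i/pP\rfloor!$ divides $\lfloor j/P\rfloor!$. By Lemma \ref{binom},
\begin{equation}\label{entry}
\|\widetilde C_{(a,i),(b,j)}\|\leq|\rho_i\tau_j|.
\end{equation}
Multiplication by $Q$ does not change $\det A$. With Lemma \ref{zeros}, this gives the factorization with $\|H\|\leq1$.

One checks directly that $m(l)=\int_0^n(p\,\mathbf 1_{t<l\leq pt}-\mathbf 1_{t/p<l\leq t})\,dt$. By Lemma \ref{anchor} and \eqref{count},
\begin{equation*}
v(H(0))=\int_0^n\Bigl(p-\bar\chi+(p+1)\lfloor t/pP\rfloor-p\Lambda(t)+\Lambda(t/p)\Bigr)dt.
\end{equation*}
The function $\Lambda(t)-t/E$ has period $E$ and mean $\frac12-\frac{\bar\chi}{p-1}$. Since $\frac{p+1}{pP}-\frac pE+\frac1{pE}=0$, the integrand has period $pE$. Its mean is
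\begin{equation*}
p-\bar\chi-\frac{p+1}2-(p-1)\Bigl(\frac12-\frac{\bar\chi}{p-1}\Bigr)=0.
\end{equation*}
So the integral is bounded independently of $n$.

(ii) Put $(\theta_i,\theta_i')=(\rho_i,\tau_i)$ for $i\geq n$, and $(\theta_i,\theta'_i)=(\tau_i^{-1},\rho_i^{-1})$ for $i<n$. As $\|H\|\geq|H(0)|$, formula \eqref{cramer} for $\widetilde C$ and \eqref{entry} give $\|\widetilde C^\sharp_{xy}\|\lesssim|\theta_i\theta'_j|$.

To return to $C$, we claim that in each block
\begin{equation}\label{tri}
|(Q^{\pm1})_{ii'}|\leq(i-i'+1)\,p^{(i-i')/P}\,|\rho_i/\rho_{i'}|\qquad(i'\leq i).
\end{equation}
This is clear if $(i',i]$ contains no multiple of $pP$. Otherwise let $pe$ be such a multiple with maximal valuation. By Lemma \ref{product}, $|e|\leq p^{(i-i')/P}|\rho_i/\rho_{i'}|$. For $u\geq1$, the coefficient of $z^{pe-u}$ in $Q_{pe}=Q_p^e$ has absolute value at most $u|e|$, by the binomial theorem. Also $Q_{pe+u}=Q_{pe}Q_u$. Now restrict $Q$ to the degrees in $[i',i]$, and divide it into blocks at the degree $pe$. We have shown that the lower left block has norm at most $(i-i')|e|$. The same then holds for the inverse, which proves \eqref{tri}.

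Write $Q^{-1}=\sm{R_-}{0}{R_0}{R_+}$. A direct computation gives
\begin{equation*}
C^\sharp=\begin{pmatrix}1&0\\0&R_+\end{pmatrix}\widetilde C^\sharp\begin{pmatrix}R_-^{-1}&0\\0&1\end{pmatrix}-\begin{pmatrix}0&0\\R_0R_-^{-1}&0\end{pmatrix}.
\end{equation*}
By triangularity, only degrees within $\ell$ of $n$ contribute to the entry at $(x,y)$. So \eqref{tri} yields
\begin{equation}\label{first}
\|C^\sharp_{xy}\|\lesssim|\theta_i\theta'_j|.
\end{equation}

Finally we use a symmetry. Put $\beta_x=(-1)^i\binom{\kappa(\mu)}{i}(\det g_a)^{\kappa(\mu)}$. For $a\neq b$,
\begin{equation*}
\sum_{i,j}\beta_xC_{xy}\,t_1^it_2^j=\det\Bigl(g_a\tbinom1{t_1},\,g_b\tbinom1{t_2}\Bigr)^{\kappa(\mu)},
\end{equation*}
where the arguments of the determinant are column vectors. So $(\beta_xC_{xy})$ is symmetric or antisymmetric. The formula defining $C^\sharp$ then shows that $\beta_xC^\sharp_{xy}=\pm\beta_yC^\sharp_{yx}$. By Lemma \ref{binom} and \eqref{first} for the pair $(y,x)$,
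\begin{equation*}
\|C^\sharp_{xy}\|\lesssim|\theta_j\tau_j|\cdot|\theta'_i/\tau_i|.
\end{equation*}
The first factor is $p^{\lfloor j/pP\rfloor}$ if $j\geq n$, and $1$ otherwise. The second is $p^{-\lfloor i/pP\rfloor}$ if $i<n$, and $1$ otherwise. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Put
\begin{equation*}
\sigma(\mu)=\prod_{l\in\Lambda}(1-\mu/\mu_l)^{m'(l)}.
\end{equation*}
By \eqref{count}, $\log_p\|\sigma\|=\Lambda(n)-\Lambda(n/p)=n/pP+O(1)$. So $f=\sigma^{-q}C^\sharp_{xy}$ satisfies $\|f\|\lesssim1$ by Lemma \ref{gauss}, and $|f(0)|\leq p$ by Lemma \ref{anchor}. Let
\begin{equation*}
G=H\cdot\prod_l(\mu-\mu_l)^2,
\end{equation*}
where $l$ runs over the elements of $\Lambda$ with $l\leq pn$ and $|l-n|\leq\ell$. Then $\|G\|\leq1$, and $fG\in\Q_p\langle\mu\rangle$ by \eqref{cramer} and Lemma \ref{zeros}. Every $\varphi\in\Q_p\langle\mu\rangle$ satisfies $|\varphi(\mu)-\varphi(0)|\leq|\mu|\,\|\varphi\|$. Applying this to $\varphi=(f-f(0))G$ gives
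\begin{equation}\label{lip}
|f(\mu)-f(0)|\lesssim|\mu|/|G(\mu)|.
\end{equation}

For large $s$, Definition \ref{cut}.(i) gives $\kappa=\kappa(\mu)$ with $|\mu|\leq Pp^{-3s}<|H(0)|$. Hence $|H(\mu)|=|H(0)|$. Definition \ref{cut}.(ii), with $k=n-1+l$, gives
\begin{equation*}
v(\mu-\mu_l)\leq\nu(\kappa-k)\leq s+\epsilon|l-n|\qquad(l\in\Lambda,\ l\leq pn).
\end{equation*}
In particular, $\det A(\kappa)\neq0$. The $\mu_l$ form a progression with difference $1$, so Lemma \ref{product} shows that $|G(\mu)|^{-1}\lesssim p^{2s+2\epsilon\ell}$. The right hand side of \eqref{lip} is therefore $\lesssim p^{2\epsilon\ell-s}$. Choosing $P$ with $c'/P\leq\epsilon$ gives the required estimate for $\sigma=\sigma(\mu)$.

To bound $v(\sigma)$, apply Lemma \ref{product} to $\prod(\mu-\mu_l)$ and to $\prod\mu_l$, on each of the ranges $(n/p,n]$ and $(n,pn]$. This gives $|v(\sigma)|\leq2M_\kappa(3pn)+2\log_p(pn)$, which is $O(M_\kappa(3pn))$.
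\end{proof}

\section{Slope decompositions}
We return to the setup of section 2 and fix $r\in(0,1)^d$. Constants may depend on all these data, but not on the cuts. We write $1_w$ for the $w$th basis vector of $\mathbb R^d$.
\begin{proposition}\label{gap}
Fix $w$, and put $\eta=\frac12\min(r_w,1-r_w)$ and $\epsilon=\eta/3$. Let $s$ be sufficiently large. For every $(\epsilon,s)$-cut $n$ for $\kappa_w$, there are a real number $t(n)=n+O(M_{\kappa_w}(3pn))$ and an idempotent $e$ on $S_r$ with the following properties.
\begin{enumerate}[(i)]
\item Every bounded operator commuting with $U_w$ commutes with $e$.
\item On the kernel of $e$ we have $p^{mt(n)}\|U_w^m\|\to0$ as $m\to\infty$. On the image of $e$, the operator $U_w$ is invertible and $p^{-mt(n)}\|U_w^{-m}\|\to0$.
\item We have $\|e\|\leq c$, and for $\phi\in S_{r+\eta1_w}$,
\begin{equation*}
\|\phi(1-e)\|_r\leq c\,p^{-\eta n}\|\phi\|_{r+\eta1_w},\qquad\|\phi e\|_r\leq c\,p^{\eta n}\|\phi\|_{r-\eta1_w}.
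\end{equation*}
\end{enumerate}
\end{proposition}
\begin{proof}
We use the coordinates of Lemma \ref{factor}. Let $\mathcal F$ and $\mathcal F'$ be the completions of $\mathcal H[z_w]$ for the norms
\begin{equation*}
\max_i\|f_i\|p^{r_w(i-n)}\qquad\text{and}\qquad\max_i\|f_i\|p^{(r_w-1)(i-n)}.
\end{equation*}
Thus $\mathcal F$ is $S_r$ with a rescaled norm, and $\Xi=\diag(p^{j-n})\Theta$ is an isometric isomorphism $\mathcal F'\to\mathcal F$. With $\sigma$ as in Theorem \ref{local}, put
\begin{equation*}
T=p^{-n}\sigma^{-1}U_w=\sigma^{-1}C\,\Xi,\qquad\Psi=(\sigma^{-1}C)^\sharp,\qquad\Psi^\circ=C^\sharp(\kappa_w^\circ).
\end{equation*}
We regard $\Psi$ and $\Psi^\circ$ as maps $\mathcal F'_-\oplus\mathcal F_+\to\mathcal F_-\oplus\mathcal F'_+$. In the operator norm, an entry in degrees $(i,j)$ is weighted by a factor of at most $p^{-2\eta(|i-n|+|j-n|)}$. So Theorem \ref{local} and Lemma \ref{anchor} give
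\begin{equation}\label{close}
\|\Psi-\Psi^\circ\|\leq cp^{-s},\qquad\|u\Psi\|\leq c\,p^{-\eta|i-n|}\|u\|\quad\text{for }u\text{ of pure degree }i.
\end{equation}

The $h\times h$ matrices over $\mathcal O_L[\Iw^{(w)}]$ form a finite ring modulo those which act on $\mathcal H$ with norm at most $p^{-1}$. So there is $m_0\geq1$ with $\|X^{2m_0}-X^{m_0}\|\leq p^{-1}$ for every such matrix $X$. Fix $\varrho>1$ with $\varrho^{m_0}<p^{\eta}$. We work with Laurent series in a variable $Y$ converging on $|Y|=\varrho$, as in Appendix B. Let
\begin{equation*}
\Delta=\diag\bigl((Y\Xi)^{-1},Y\Xi\bigr):\mathcal F_-\oplus\mathcal F'_+\to\mathcal F'_-\oplus\mathcal F_+.
\end{equation*}

We first show that $1-\Psi^\circ\Delta$ has an inverse which is bounded independently of $n$ and $s$. By Lemma \ref{anchor} it is block triangular, and the off-diagonal block has norm at most $p$. The map $A^{-1}:\mathcal F'_-\to\mathcal F_-$ has norm at most $1$, as $pA^{-1}$ is integral and the weighting factors are at most $p^{-1}$. So the first diagonal block differs from $1$ by an operator of norm at most $\varrho^{-1}$.

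The second diagonal block is $1-YT_+$, where $T_+=A'(\kappa_w^\circ)\Xi$ has norm at most $1$. Up to an operator of norm at most $p^{-\eta}$, the operator $T_+$ equals its component in degrees $(n,n)$. That component is a matrix $X$ as above. Hence $\|\varphi(T_+)\|\leq p^{-\eta}$ for $\varphi(X)=X^{2m_0}-X^{m_0}$. On the other hand, $\varphi(Y^{-1})$ has an inverse of norm $\varrho^{m_0}<p^\eta$. So $\varphi(Y^{-1})-\varphi(T_+)$ has an inverse of norm $\varrho^{m_0}$. This element is the product of $1-YT_+$ and a commuting element of norm at most $1$, and our claim follows.

By \eqref{close}, for large $s$ the operator $1-\Psi\Delta$ also has a uniformly bounded inverse. Consider now the equation $f(1-YT)=\phi$. Put $f'=\sigma^{-1}fC$ and $u=(f'_-,f_+)$. The map $f\mapsto u$ is an isomorphism, as $A$ is invertible, and $u\Psi=(f_-,f'_+)$. The equation $f=\phi+Yf'\Xi$ is therefore equivalent to
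\begin{equation*}
u(1-\Psi\Delta)=\phi',\qquad\text{where }\phi'=\bigl(-\phi_-(Y\Xi)^{-1},\phi_+\bigr).
\end{equation*}
Thus $1-YT$ is invertible. Lemma \ref{riesz} provides an idempotent $e$ satisfying (i) and (ii), with $t(n)=n+v(\sigma)+\log_p\varrho$.

Since $u-\phi'=\phi'\Psi\Delta(1-\Psi\Delta)^{-1}$, both $u-\phi'$ and $u\Psi$ have norm at most $c\|\phi'\Psi\|$. Hence so do $f_+-\phi_+$ and $f_-$. The constant term of $f$ as a series in $Y$ is $\phi(1-e)$. By \eqref{close} we obtain
\begin{equation*}
\|\phi e-\phi_-\|_r\leq c\max_ip^{-\eta|i-n|}\|\phi_iz_w^i\|_r,
\end{equation*}
which implies (iii).
\end{proof}
The statement of Proposition \ref{gap} does not involve the representatives chosen in Lemma \ref{factor}. We can therefore apply it at all primes above $p$ at once.

Suppose that no $\kappa_w$ is Liouville. For each $w$, choose $s$ as in Lemma \ref{cutsexist} and large enough for Proposition \ref{gap}. We can then find cuts $n_{w,1}<n_{w,2}<\cdots$ such that the numbers $t_{w,j}=t(n_{w,j})$ are positive and increasing, and
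\begin{equation}\label{spacing}
n_{w,j+1}-n_{w,j}=O\bigl(M_{\kappa_w}(6pn_{w,j})\bigr).
\end{equation}
Indeed, given a large cut $n$, apply Lemma \ref{cutsexist} with $T=n+cM_{\kappa_w}(6pn)$ for a large constant $c$. The new cut is less than $2n$, because $M_{\kappa_w}(T)=o(T)$.

Let $e_{w,j}$ be the corresponding idempotents, and put $e_{w,0}=0$ and $n_{w,0}=t_{w,0}=0$. By (i) they all commute. For $j<j'$ we have $e_{w,j}(1-e_{w,j'})=0$, since by (ii) the operator $1=U_w^mU_w^{-m}$ tends to zero on its image. For $\mathbf j\in\N^d$ we put
\begin{equation*}
\pi_{\mathbf j}=\prod_w(e_{w,j_w+1}-e_{w,j_w}),\qquad\Omega_{\mathbf j}=\prod_w[n_{w,j_w},n_{w,j_w+1}]\subset\mathbb R^d.
\end{equation*}
The $\pi_{\mathbf j}$ are mutually orthogonal idempotents of uniformly bounded norm.
\begin{theorem}\label{blocks}
Suppose that no $\kappa_w$ is Liouville.
\begin{enumerate}[(i)]
\item Every $\phi\in S_r$ is the sum of the convergent series $\sum_{\mathbf j}\phi\pi_{\mathbf j}$.
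\item The image of $\pi_{\mathbf j}$ is finite-dimensional. Over $\overline L$, it is the sum of the generalized eigenspaces whose slope vector satisfies $t_{w,j_w}\leq\lambda_w<t_{w,j_w+1}$ for all $w$.
\item There are a constant $c_0$ and a bijection from monomials to slope vectors, which sends a monomial of degree $\mathbf i$ to a slope vector of some $\pi_{\mathbf j}$ with $\dist(\mathbf i,\Omega_{\mathbf j})\leq c_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Distances are taken in the maximum norm. For a monomial $\phi$ of degree $\mathbf i$, Proposition \ref{gap}.(iii) shows that $\phi e_{w,j}\to\phi$ as $j\to\infty$, and that
\begin{equation*}
\|\phi\pi_{\mathbf j}\|_r\leq c\,p^{-\eta_0\dist(\mathbf i,\Omega_{\mathbf j})}\|\phi\|_r
\end{equation*}
for a constant $\eta_0>0$. This proves (i) for monomials. The general case follows because the finite sums of the $\pi_{\mathbf j}$ are uniformly bounded.

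Choose $c_0$ with $cp^{-\eta_0c_0}\leq\frac12$. Say that a monomial of degree $\mathbf i$ and an index $\mathbf j$ are \emph{adjacent} if $\dist(\mathbf i,\Omega_{\mathbf j})\leq c_0$. Each has only finitely many neighbours. The ultrametric inequality has two consequences.

First, let $\pi$ be a finite sum of distinct $\pi_{\mathbf j}$. If $\phi=\phi\pi$ involves no monomial adjacent to one of these $\mathbf j$, then $\|\phi\|_r\leq\frac12\|\phi\|_r$, so $\phi=0$. Thus the rank of $\pi$ is at most the number of adjacent monomials. In particular it is finite, and (ii) follows from Proposition \ref{gap}.(i) and (ii).

Second, take a finite set of monomials, and let $\pi$ be the sum of the $\pi_{\mathbf j}$ over their neighbours. For $\phi$ in their span, (i) gives $\|\phi-\phi\pi\|_r\leq\frac12\|\phi\|_r$. Thus the rank of $\pi$ is at least the number of these monomials.

Join each monomial to all slope vectors of the adjacent $\pi_{\mathbf j}$. This bipartite graph is locally finite, and we have verified Hall's marriage condition on both sides. So there are injections along its edges in both directions. The Cantor--Bernstein construction turns them into a bijection along its edges.
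\end{proof}
\begin{proof}[Proof of Theorem \ref{introlabel}]
Use the bijection of Theorem \ref{blocks}.(iii). If $\mathbf i$ is adjacent to $\mathbf j$, then $n_{w,j_w}\leq i_w+c_0$. By \eqref{spacing} and the estimate for $t(n)$, both $t_{w,j_w}$ and $t_{w,j_w+1}$ lie within $cM_{\kappa_w}(ci_w)$ of $i_w$. This proves the first assertion.

The corresponding slope of $U_p$ is thus $|\mathbf i|+O(\max_wM_{\kappa_w}(c|\mathbf i|))$, and the error is $o(|\mathbf i|)$. Counting lattice points in a simplex, we find
\begin{equation}\label{remainder}
N_\kappa(t)=\frac h{d!}\,t^d+O\bigl(t^{d-1}\max_wM_{\kappa_w}(ct)\bigr).
\end{equation}
The remaining assertions follow from remark (iii) in subsection 3.1.
\end{proof}

\section{Failure of the Weyl law at Liouville weights}
We now show that the Diophantine hypothesis cannot be weakened. For a matrix $T$ with integral entries and a real number $t$, put
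\begin{equation*}
\Phi_T(t)=\sup_{I,J}\bigl(t\,\#I-v(\det T_{I,J})\bigr),
\end{equation*}
where the supremum runs over all finite minors, including the empty one. This is additive in direct sums, and $\Phi_{p^aT}(t)=\Phi_T(t-a)$. By the Cauchy--Binet formula, it does not increase when $T$ is multiplied by an integral matrix.
\begin{proposition}\label{converse}
If some $\kappa_w$ is Liouville, then \eqref{weyl} fails.
\end{proposition}
\begin{proof}
We may assume that $p^{1/2}\in L$. Take $r=\frac12 1_w$, and use the monomials of Lemma \ref{factor}, scaled to norm $1$. The product of the $U_{w'}$ with $w'\neq w$ has a matrix of the form $\Theta'\diag(p^{|\mathbf j|})$. Here $\Theta'$ is integral and $\mathbf j\in\N^{d-1}$ is the degree in the other variables. Hence
\begin{equation*}
U_p=\Theta'\Bigl(\bigoplus_{\text{vertices}}\ \bigoplus_{\mathbf j\in\N^{d-1}}p^{|\mathbf j|}T\Bigr)\Theta,\qquad T_{(a,i),(b,j)}=p^{(i+j)/2}C_{(a,i),(b,j)}.
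\end{equation*}
The coefficients of $\det(1-XU_p)$ are sums of minors, up to sign. So
\begin{equation}\label{hodge}
\int_0^tN_\kappa(t')\,dt'=\sum_{\text{slopes }\lambda}(t-\lambda)_+\leq\Phi_{U_p}(t)\leq\sum_{\text{vertices}}\sum_{\mathbf j}\Phi_T(t-|\mathbf j|).
\end{equation}
For an integer $n$, let $\mathsf N$ be the set of indices of degree less than $n$. Let $\mathcal E(I)$ be the sum of $|i-n|$ over the $(a,i)$ in the symmetric difference $I\triangle\mathsf N$. Then
\begin{equation}\label{defect}
(p+1)\sum_{i\geq0}(n-i)_+-\Phi_T(n)=\inf_{I,J}\Bigl(\frac{\mathcal E(I)+\mathcal E(J)}2+v(\det C_{I,J})\Bigr)\geq0.
\end{equation}

By assumption, there are $\epsilon>0$ and arbitrarily large integers $k$ with $\nu(\kappa_w-k)\geq\epsilon k$. We claim that for large such $k$ and $2k/5\leq n\leq k/2$, the quantity \eqref{defect} is at least $c_1k^2$, with $c_1>0$ independent of $k$. Put $u=\#(I\triangle\mathsf N)+\#(J\triangle\mathsf N)$. If $u\geq k/10$, the terms $\mathcal E$ suffice, since there are only $p+1$ indices of each degree.

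Let $u<k/10$. The matrix $A(k)$ has rank at most $k+1$, by \eqref{poly}. Expanding $(\gamma+\delta t)^{\kappa_w-k}$ shows that the entries of $A(\kappa_w)-A(k)$ have valuation at least $\epsilon k-\log_pk$. In $C_{I,J}$, replace the entries coming from $A(\kappa_w)$ by those of $A(k)$. The resulting integral matrix has corank at least $(p+1)n-k-1-u\geq k/10-1$. Hence
\begin{equation*}
v(\det C_{I,J})\geq(k/10-1)(\epsilon k-\log_pk),
\end{equation*}
which proves the claim.

Now take $t=\lfloor k/2\rfloor$ in \eqref{hodge}. The claim applies to all $\mathbf j$ with $|\mathbf j|\leq k/10-1$, and there are $h/(p+1)$ vertices. Thus
\begin{equation*}
\int_0^tN_\kappa(t')\,dt'\leq h\sum_{\mathbf i\in\N^d}(t-|\mathbf i|)_+-c_2t^{d+1}
\end{equation*}
for a constant $c_2>0$ and arbitrarily large $t$. The first term on the right is asymptotic to $ht^{d+1}/(d+1)!$, so this contradicts \eqref{weyl}.
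\end{proof}
Theorem \ref{introiff} follows from \eqref{remainder} and Proposition \ref{converse}.

\appendix
\section{Valuations of products}
Both lemmas below are standard. The first compares a product of small divisors with its smallest factor; for qualitative versions see \cite[\S13.1]{Ke} and \cite[Appendix B]{BB}.
\begin{lemma}\label{product}
For $\mu\in\Z_p$ and $m\geq1$,
\begin{equation*}
v(m!)\leq\sum_{u=0}^{m-1}v(\mu-u)\leq v((m-1)!)+\max_{0\leq u<m}v(\mu-u).
\end{equation*}
\end{lemma}
\begin{proof}
The first inequality says that $\binom\mu m\in\Z_p$. If the maximum is attained at $u_0$, then $v(\mu-u)\leq v(u-u_0)$ for $u\neq u_0$. The product of these differences is $\pm u_0!\,(m-1-u_0)!$, which divides $(m-1)!$.
\end{proof}
The second is a form of Amice's estimate \cite{Am}. We use the notation of section 4.
\begin{lemma}\label{binom}
For $k\in\Z$ and $u\geq0$, we have $P^{-1}|\tau_u|\leq\bigl\|\binom{k+E\mu}{u}\bigr\|\leq|\tau_u|$.
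\end{lemma}
\begin{proof}
Let $P=p^e$. The Gauss valuation of $\prod_{j<u}(k-j+E\mu)$ is $\sum_{a=1}^e\#\{0\leq j<u:p^a\mid k-j\}$. The $a$th term is $\lfloor u/p^a\rfloor$ or $\lfloor u/p^a\rfloor+1$. It remains to subtract $v(u!)=\sum_{a=1}^e\lfloor u/p^a\rfloor+v(\lfloor u/P\rfloor!)$.
\end{proof}

\section{Projectors from resolvents}
Let $V$ be a Banach space over $L$ and let $\varrho>0$. Consider the series $\sum_{m\in\Z}R_mY^m$, where the $R_m$ are bounded operators on $V$ and $\|R_m\|\varrho^m\to0$ as $|m|\to\infty$. They form a Banach algebra with norm $\max_m\|R_m\|\varrho^m$.
\begin{lemma}\label{riesz}
Let $T$ be a bounded operator such that $1-YT$ has an inverse $\sum R_mY^m$ in this algebra. Then $e=1-R_0$ is an idempotent which commutes with every bounded operator commuting with $T$. On its kernel, $\varrho^m\|T^m\|\to0$ as $m\to\infty$. On its image, $T$ is invertible and $\varrho^{-m}\|T^{-m}\|\to0$.
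\end{lemma}
\begin{proof}
An operator commuting with $T$ commutes with the inverse of $1-YT$, hence with each $R_m$. Comparing coefficients gives $R_m=T^mR_0$ and $e=-T^mR_{-m}$ for $m\geq1$. It also gives $R_{-m}=T^jR_{-m-j}$, so $R_{-m}R_0=R_{-m-j}R_j$. The last product tends to $0$ as $j\to\infty$. Hence $R_{-m}R_0=0$ and $eR_0=0$. So $e$ is idempotent, $T^m$ equals $R_m$ on its kernel, and $-R_{-m}$ inverts $T^m$ on its image.
\end{proof}

\end{document}
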